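\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\TV}{\mathrm{TV}}
\DeclareMathOperator{\Hom}{Hom}
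\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\MCG}{MCG}

\title{Strictly Compressed Subgroups are Almost Measure Preserving\\ on Unitary Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A subgroup $H$ of rank $k$ in a free group gives rise to $k$ random elements of every compact group: substitute independent Haar-random elements in a basis of $H$. If $H$ is a free factor, these are again independent and Haar distributed. Puder and Parzanchevski proved the converse, and showed that on symmetric groups the deviation is measured by the primitivity rank $\pi(H)$.

We prove that on $\SU(N)$ the primitivity rank controls the entire joint law. If $\pi(H)>k$, the law is within total variation distance $O(N^{k-\pi(H)})$ of that of $k$ independent Haar matrices, and the exponent cannot be improved in general. If $\pi(H)<k$, the two laws are mutually singular. It follows that the measure induced by an arbitrary tuple of words is asymptotically the one it induces inside an overgroup of smallest rank, and that any number of non-powers, distinct up to conjugation and inversion, have asymptotically independent spectra.

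The proof rests on a spectral gap for the Jacobian of $H$ in the regular representation, which we deduce from the inequality $\pi(H)>k$ alone.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\F_r$ be the free group with basis $x_1,\dots,x_r$, and let $H\le\F_r$ be a subgroup with basis $h_1,\dots,h_k$, where $1\le k<\infty$. For a compact group $G$, substitution defines a map
\[
\h=(h_1,\dots,h_k)\colon G^r\to G^k,
\]
which is just the restriction map $\Hom(\F_r,G)\to\Hom(H,G)$. We write $m$ for the Haar probability measure on any power of $G$, and $\mu_H$ for the image of $m$ under $\h$. For example, if $H=\langle[x,y],[x,z]\rangle$, then $\mu_H$ is the joint law of two commutators of Haar-random elements which share one entry. For $k=1$, it is the word measure of $h_1$. A change of basis of $H$ acts on $G^k$ by a homeomorphism preserving $m$, so the distance between $\mu_H$ and $m$ depends only on $H$.

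\subsection*{Measure preservation and the primitivity rank}

If $H$ is a free factor of $\F_r$, then $\mu_H=m$. The failure to be a free factor is measured by the \emph{primitivity rank}
\[
\pi(H)=\min\{\rk L \mid H\le L\le\F_r,\ H\text{ is not a free factor of }L\},
\]
which is infinite exactly for free factors.

\begin{thm}[{Puder--Parzanchevski \cite[Theorem 1.8]{PP15}}]\label{thm:PP}
Suppose that $\pi(H)<\infty$. The expected number of common fixed points of a $\mu_H$-random tuple in the symmetric group $S_N$ is
\[
N^{1-k}\left(1+C\cdot N^{k-\pi(H)}+O\big(N^{k-\pi(H)-1}\big)\right)
\]
for a positive integer $C$.
\end{thm}

This theorem is the model for a series of results which read the algebra of a word from its measures. Magee and Puder \cite{MP21} recognize surface words from expected traces in unitary, orthogonal and generalized symmetric groups, and finite groups were later shown to suffice \cite{Wil21,AF25}.

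On unitary groups, the expected value of every product of traces has an expansion in $1/N$ whose terms are indexed by surfaces \cite{MP19}. For a single word $w$, Brodsky \cite{Bro22} showed that every fixed moment differs from its Haar value by $O(N^{1-\pi(w)})$. Magee and de la Salle \cite{MdlS26} bounded the expected characters up to degree a small power of $N$. These results concern test functions of low degree. They do not see the spacing of neighbouring eigenvalues, or even whether the measure has a density. At small scales there are ball estimates for word measures and mixing results for their convolution powers \cite{AGL24,Mix26}, in parallel with the theory for finite simple groups \cite{LST19}.

\subsection*{How far is $\mu_H$ from Haar measure?}

From now on $G=\SU(N)$. Our main result compares $\mu_H$ with $m$ on all bounded test functions at once. The exponent of Theorem \ref{thm:PP} reappears.

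\begin{thm}\label{thm:main}
Let $H\le\F_r$ be a subgroup of rank $k$ which is not a free factor.
\begin{enumerate}
\item If $\pi(H)>k$, then $\|\mu_H-m\|_{\TV}=O\big(N^{k-\pi(H)}\big)$.
\item If $\pi(H)<k$, then $\mu_H$ and $m$ are mutually singular for every $N\ge 2$.
\end{enumerate}
\end{thm}

The second part is a dimension count, and the content is in the first. It says that every statement about $k$ independent Haar matrices, on any scale, transfers to the matrices $h_1,\dots,h_k$ with an error of $O(N^{k-\pi(H)})$ in probability. This includes the local eigenvalue statistics and the eigenvectors of any polynomial in them. For instance, inspecting the quotients of its core graph shows that $H=\langle[x,y],[x,z]\rangle$ has $\pi(H)=3$. So the pair $([U,V],[U,W])$ can be coupled with two independent Haar matrices so as to be \emph{equal} to them with probability $1-O(1/N)$.

The hypothesis of the first part has a simple meaning. Following Dicks and Ventura \cite{DV96}, a subgroup is \emph{compressed} if no overgroup has smaller rank.

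\begin{defn}
A finitely generated $H\le\F_r$ is \emph{strictly compressed} if $\rk L>\rk H$ for every $L$ with $H\lneq L\le\F_r$. Equivalently, $\pi(H)>\rk H$.
\end{defn}

Thus $\langle w\rangle\neq1$ is strictly compressed if and only if $w$ is not a proper power. Every finitely generated $H$ lies in a strictly compressed subgroup $\overline H$: among the overgroups of $H$ of smallest rank, take one which is maximal under inclusion. Theorem \ref{thm:main} therefore says something about every tuple of words.

\begin{cor}\label{cor:closure}
Let $w_1,\dots,w_s\in\F_r$ generate $H\ne1$. Evaluate these words on independent Haar matrices in two ways: as words in $x_1,\dots,x_r$, and as words in a basis of $\overline H$. The two joint laws are at total variation distance $O\big(N^{\rk\overline H-\pi(\overline H)}\big)$, which is $O(1/N)$.
\end{cor}

So in the limit, unitary groups forget how $\overline H$ sits inside $\F_r$. If we only look at spectra, there is no restriction on the number of words.

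\begin{cor}\label{cor:spectra}
Let $w_1,\dots,w_k\in\F_r$ be non-trivial words which are not proper powers, and assume that $w_i$ is not conjugate to $w_j^{\pm1}$ for $i\ne j$. The joint law of their $k$ spectra is within total variation distance $O(1/N)$ of the joint law of the spectra of $k$ independent Haar matrices.
\end{cor}

\begin{rem}\label{rem:boundary}
Theorem \ref{thm:main} does not decide the boundary case $\pi(H)=k$. There the distance does not tend to zero unless $H$ is malnormal (see Section \ref{sec:proofs}), which covers $k=1$. We leave open the case of malnormal subgroups with $\pi(H)=k\ge2$.
\end{rem}

\subsection*{The exact rate, and the Jacobian}

We prove more than an upper bound. A \emph{trace monomial} on $G^k$ is a function $T=\Tr(u_1)\cdots\Tr(u_\ell)$, where $u_1,\dots,u_\ell$ are non-trivial words in the $k$ coordinates. For large $N$, the difference $\mu_H(T)-m(T)$ is a rational function of $N$. Let $\kappa(H)\in\Z_{\ge0}\cup\{\infty\}$ be its smallest order of vanishing at $N=\infty$, over all $T$.

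\begin{thm}\label{thm:expansion}
Let $H$ be strictly compressed. For every $A>0$ there is $l$ such that $\mu_H$ is within total variation distance $O(N^{-A})$ of a signed measure whose density is a polynomial of degree at most $l$ in the matrix entries and their conjugates. Moreover, $\kappa(H)\ge\pi(H)-k$, and if $\kappa(H)<\infty$ then
\[
\|\mu_H-m\|_{\TV}=\Theta\big(N^{-\kappa(H)}\big).
\]
If $\kappa(H)=\infty$, the distance is $O(N^{-A})$ for every $A$.
\end{thm}

In other words, the surface expansion of \cite{MP19} is valid in total variation. The surface word $[x_1,y_1]\cdots[x_g,y_g]$ has primitivity rank $2g$ and, by Frobenius' formula, expected trace $N^{1-2g}$. So it attains the bound in Theorem \ref{thm:main}.

The primitivity rank enters the analysis through the \emph{Jacobian} of $H$. This is the $k\times r$ matrix $J=(\partial_ih_j)_{j,i}$ of Fox derivatives, with entries in $\Z[\F_r]$. Its image in the adjoint representation is the differential of $\h$.

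\begin{thm}\label{thm:gap}
If $H$ is strictly compressed, then $JJ^*$ is invertible as an operator on $\ell^2(\F_r)^k$.
\end{thm}

Jaikin-Zapirain \cite{Jai24} proved that compressed subgroups are $L^2$-independent, which means that $JJ^*$ is injective. Theorem \ref{thm:gap} says that one more unit of rank moves the whole spectrum away from zero.

\subsection*{Overview of the proof}

The proof treats high and low frequencies by different means. Theorem \ref{thm:gap} and the strong convergence theorem of Bordenave and Collins \cite{BC24} show that $\h$ is a uniform submersion outside a set of exponentially small measure. We may then lift invariant vector fields from $G^k$ to $G^r$ and integrate by parts, as in Malliavin calculus. (Approximate transport maps were used for perturbative several-matrix models in \cite{FG16}; for a different route to local statistics of polynomials see \cite{GHW26}.) The leading term of the divergence of the lifts vanishes identically. As a result, the density of $\mu_H$ is as smooth as a polynomial of bounded degree, uniformly in $N$.

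It remains to control the Fourier components of degree up to a small power of $N$. Malnormality of $H$ makes the component of degree $l$ decay like $N^{-\delta l}$, and the surface expansion gives the exponent $k-\pi(H)$ for the finitely many components that matter. In both parts we obtain uniformity from the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}.

Section \ref{sec:prelim} collects background. We prove Theorem \ref{thm:gap} in Section \ref{sec:gap}, the smoothness estimate in Section \ref{sec:reg}, and the Fourier estimates in Section \ref{sec:fourier}. These are combined in Section \ref{sec:proofs}. Section \ref{sec:open} lists some questions.

\subsection*{Notation}

We write $\F=\F_r$, $\mu=\mu_H$, $\nu(\phi)=\int\phi\,d\nu$ and $\|\nu\|_{\TV}=\sup_{|\phi|\le1}|\nu(\phi)|$. The norms $\|\cdot\|_q$ and the expectation $\E$ refer to $m$, and $\Tr$ is the unnormalized trace. Asymptotic notation refers to $N\to\infty$. Constants may depend on $H$ and on parameters that have been fixed, but never on $N$.

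\section{Preliminaries}\label{sec:prelim}

\subsection*{Core graphs and malnormality}

Let $\Gamma_H$ be the Stallings core graph of $H$ (see \cite[Section 3]{PP15}). Its edges are directed and labeled by $x_1,\dots,x_r$, and it is \emph{folded}: two edges with the same label cannot share their initial vertex or their terminal vertex. We take $h_1,\dots,h_k$ to be the basis given by a spanning tree. If $H\le L$, the image of $\Gamma_H$ in $\Gamma_L$ represents a free factor of $L$. Hence the overgroups of smallest rank are represented by quotients of $\Gamma_H$. There are finitely many of these, so $\overline H$ exists.

\begin{lem}\label{lem:malnormal}
A strictly compressed subgroup is malnormal. In particular, no non-trivial reduced word labels closed paths at two distinct vertices of $\Gamma_H$.
\end{lem}

\begin{proof}
If $g\notin H$, then $\langle H,g\rangle$ has rank $k+1$. Free groups are Hopfian, so $h_1,\dots,h_k,g$ is a basis of it, and $H\cap gHg^{-1}=1$. Now let $u$ label closed paths at distinct vertices, reached from the root by words $p$ and $p'$. Then $pup^{-1}$ and $p'up'^{-1}$ lie in $H$ and $p'p^{-1}$ does not, so $u=1$.
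\end{proof}

\subsection*{Analysis on $\SU(N)$}

Give $\g=\mathfrak{su}(N)$ the inner product $-\Tr(XY)$, and let $\B$ be an orthonormal basis. For all matrices $A,A'$,
\begin{equation}\label{eq:complete}
\sum_{Z\in\B}ZAZ=-\Tr(A)+\frac AN,\qquad
\sum_{Z\in\B}\Tr(ZA)\Tr(ZA')=-\Tr(AA')+\frac{\Tr(A)\Tr(A')}N .
\end{equation}
Every power of $G$ carries the product metric, its Laplacian $\Delta$ and the heat semigroup $P_t=e^{t\Delta}$. The Ricci curvature is $N/2$. By the Bakry--\'Emery criterion \cite[Chapter 5]{BGL14}, every smooth $u>0$ satisfies
\begin{equation}\label{eq:LSI}
m(u\log u)\le m(u)\log m(u)+\frac1N\,m\big(u\,|\nabla\log u|^2\big).
\end{equation}
This has two standard consequences. A $1$-Lipschitz function deviates from its mean by $s$ with probability at most $2e^{-Ns^2/4}$. Also, $\|P_t\phi\|_q\le\|\phi\|_2$ whenever $e^{Nt}\ge q-1$.

The \emph{degree} of the irreducible representation $\rho$ of $G$ with highest weight $\lambda$ is $|\rho|=\min_{t\in\Z}\sum_i|\lambda_i-t|$. For a representation of a power of $G$ we add the degrees of the factors. The matrix coefficients of the representations of degree at most $l$ span the polynomials of degree at most $l$ in the entries and their conjugates. On $G$, the eigenvalue of $-\Delta$ on $\rho$ is $c_\rho=\sum_i(\lambda_i-\bar\lambda)^2+\sum_{i<j}(\lambda_i-\lambda_j)$, where $\bar\lambda$ is the mean of the $\lambda_i$. Hence, on any power of $G$,
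\begin{equation}\label{eq:casimir}
\tfrac12N|\rho|\le c_\rho\le N|\rho|+|\rho|^2 .
\end{equation}
It follows that a polynomial $\phi$ of degree at most $l\le N$ satisfies
\begin{equation}\label{eq:hyper}
\|\phi\|_q\le(q-1)^{2l}\|\phi\|_2\qquad(q\ge2).
\end{equation}

For $l<N/2$, the representations of $G$ of degree $l$ are indexed by pairs of partitions of sizes $a$ and $b$ with $a+b=l$. When we fix $\rho$ and let $N$ grow, we mean that this pair is fixed. Then $\rho$ occurs in the traceless tensors of type $(a,b)$, and $\dim\rho=\Theta(N^l)$. Its character is a polynomial in the functions $\Tr(g^{\pm i})$, of weighted degree $l$ and with coefficients independent of $N$ \cite{Koi89}.

We write $\mu^\rho\in L^2(G^k)$ for the $\rho$-isotypic component of $\mu$. We put $\mu_l=\sum_{|\rho|=l}\mu^\rho$ and $\mu_{\le l}=\mu_0+\dots+\mu_l$. Thus $\mu_0=1$, and $\mu(\phi)=m(\phi\,\mu_{\le l})$ for every polynomial $\phi$ of degree at most $l$.

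\subsection*{Expected traces}

A monomial of degree less than $N$ in the entries and their conjugates has the same integral over $\SU(N)$ as over $\mathrm U(N)$. So the following results apply in our setting.

\begin{fact}[\cite{Rad06,MSS07}]\label{fact:gauss}
Let $u_1,\dots,u_\ell\in\F$ be non-trivial and distinct up to conjugation and inversion. Then $\Tr(u_1),\dots,\Tr(u_\ell)$ converge, with all joint moments, to independent centered complex Gaussians. The variance of the $i$-th is the largest $d$ such that $u_i$ is a $d$-th power.
\end{fact}

For non-trivial $u_1,\dots,u_\ell\in\F$, consider pairs $(\Sigma,f)$ of the following kind. The surface $\Sigma$ is compact and oriented, has no closed components, and has $\ell$ numbered boundary components with a marked point on each. The map $f$ is a homomorphism to $\F$ from the fundamental groupoid of $\Sigma$ at the marked points, and it sends the $i$-th boundary loop to $u_i$. Pairs are taken up to homeomorphisms preserving the orientation and the marked points. Let $\MCG(f)$ be the stabilizer of $f$ in the mapping class group.

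\begin{thm}[{\cite[Theorem 1.7]{MP19}}]\label{thm:MP}
For large $N$,
\[
\E\big[\Tr(u_1)\cdots\Tr(u_\ell)\big]=\sum_{(\Sigma,f)}\chi^{(2)}\big(\MCG(f)\big)\,N^{\chi(\Sigma)},
\]
with finitely many non-zero terms for each value of $\chi(\Sigma)$.
\end{thm}

All we use about the $L^2$-Euler characteristic $\chi^{(2)}$ is that it depends only on the group.

\subsection*{The polynomial method}

Let $\T$ be the algebra of formal polynomials in $N^{-1}$ and in the symbols $\Tr(u)$, $1\ne u\in\F$. Each $\Phi\in\T$ defines a function on $G^r$ for every $N$, and $\E\Phi=O(1)$ by Fact \ref{fact:gauss}. We say $\Phi$ has \emph{size} $(L,d)$ if every monomial has total word length at most $L$ and degree at most $d$ in $N^{-1}$. The next lemma is a form of the argument of \cite{CGTV}, as adapted to unitary groups in \cite{MdlS26}; see also \cite{CN26}.

\begin{lem}\label{lem:markov}
Let $\Phi\in\T$ have size $(L,d)$ with $L\ge1$, and put $D=2d+2L^2$. Suppose that $|\E\Phi|\le MN^d$ for all $N\ge2D^2$, and that $\E\Phi=O(N^{-e})$ for some $e\ge0$. Then
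\[
|\E\Phi|\le3MN^d\,(4D^4/N)^{d+e}\qquad\text{for all }N\ge4D^4 .
\]
\end{lem}

\begin{proof}
Put $q(x)=\prod_{0<j<L}(1-j^2x^2)^L$. The denominators of the Weingarten function on $S_n$ are products of $n$ factors $N+j$ with $|j|<n$ \cite{CS06}. Since $\E\Phi$ is bounded, there is therefore a polynomial $P$ of degree at most $D$ with $P(1/N)=N^{-d}q(1/N)\,\E\Phi$ for all $N>L$. For $N\ge L^2$ we have $\frac23\le q(1/N)\le1$.

Let $\|\cdot\|$ be the supremum on $[0,1/(2D^2)]$. By Markov's inequality, differentiating a polynomial of degree at most $D$ multiplies this norm by at most $4D^4$. Every point of the interval is within $1/(8D^4)$ of a point $1/N$ with $N\ge2D^2$. Hence $\|P\|\le M+\frac12\|P\|$, that is, $\|P\|\le2M$. Finally, $P$ vanishes at $0$ to order at least $e'=\lceil d+e\rceil$, so Taylor's formula gives $|P(x)|\le2M(4D^4x)^{e'}$ on the interval.
\end{proof}

\section{The Jacobian of a strictly compressed subgroup}\label{sec:gap}

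Let $R=\C[\F]$. Submodules of free $R$-modules are free \cite{Coh06}. Tensoring with the trivial module shows that a free module generated by $n$ elements has rank at most $n$.

For $L\le\F$, let $I_L$ be the left ideal generated by the elements $g-1$, $g\in L$. It is free on those $g-1$ for which $g$ lies in a basis of $L$, and $R/I_L=\C[\F/L]$. The formula $u-1=\sum_i(\partial_iu)(x_i-1)$ identifies $I=I_\F$ with the module of rows $R^r$. Under this identification the rows of $J$ are a basis of $I_H$.

\subsection{Factorizations of the Jacobian}

Fix a bi-invariant order on $\F$, and let $\D\supset R$ be the Malcev--Neumann division ring of formal series with well-ordered support. By Lewin \cite{Lew74}, the division ring generated by $R$ in $\D$ is the universal field of fractions of $R$. This has the following consequence \cite[Chapter 7]{Coh06}.

\begin{fact}\label{fact:lewin}
A matrix over $R$ which has rank $s$ over $\D$ is a product of two matrices over $R$, the first with $s$ columns and the second with $s$ rows.
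\end{fact}

The next proposition is in substance Jaikin-Zapirain's theorem that free groups are $L^2$-subgroup rigid \cite{Jai24}. We include a proof of the form we need.

\begin{prop}\label{prop:prime}
Let $H$ be strictly compressed. If $J=CJ'$, with $C$ a $k\times k$ matrix and $J'$ a $k\times r$ matrix over $R$, then $C$ has a right inverse over $R$.
\end{prop}

\begin{proof}
Let $\D I_H\subseteq\D^r$ be the span of the rows of $J$, let $s\le k$ be its dimension, and put $A=I\cap\D I_H$. This is a left ideal of $R$ containing $I_H$. We show that $A=I_H$ and $s=k$.

\emph{Step 1.} Let $B$ be a finitely generated submodule with $I_H\subseteq B\subseteq A$. By Fact \ref{fact:lewin}, $B$ lies in a submodule $B'\subseteq I$ generated by $s$ elements. These must form a $\D$-basis of $\D I_H$, so $B'\subseteq A$. An $R$-linear map from $B'$ to a $\D$-module extends $\D$-linearly to $\D I_H$, so it is zero if it vanishes on $I_H$. As $A$ is the union of the modules $B'$, we conclude:
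\begin{equation}\label{eq:dense}
\text{an $R$-linear map from $A$ to a $\D$-module which vanishes on $I_H$ is zero.}
\end{equation}

\emph{Step 2.} Let $Y=R/A$, let $v\in Y$ be the class of $1$, and let $Y_0=I/A$ be the kernel of the augmentation $\varepsilon\colon Y\to\C$. We claim that $Y_0\otimes_\C Y$, with the diagonal action of $\F$, embeds in a $\D$-module. As $Y_0$ embeds in $\D^r/\D I_H\cong\D^{r-s}$, it is enough to treat $\D\otimes_\C Y$. The formal series $\sum_g g\,[y_g]$ with well-ordered support and coefficients $y_g$ in the vector space $Y$ form a $\D$-module, in which $\F$ acts on the symbols $g$ only. The map
\[
\Big(\sum_g c_g\,g\Big)\otimes y\ \longmapsto\ \sum_g g\,[c_g\,g^{-1}y]
\]
into this module is injective and $\F$-equivariant. This proves the claim.

\emph{Step 3.} Consider the map $A\to Y\otimes Y$ given by $a\mapsto a\cdot(v\otimes v)$. Its composition with $\varepsilon\otimes1$ is $a\mapsto av=0$, so it takes values in $Y_0\otimes Y$. It vanishes on $I_H$, because $H$ fixes $v$. By Step 2 and \eqref{eq:dense}, it is zero. Thus
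\[
\sum c_g\,gv=0\quad\Longrightarrow\quad\sum c_g\,gv\otimes gv=0 .
\]
It follows that the distinct vectors in the orbit $\F v$ are linearly independent. Indeed, they are non-zero, and a shortest relation would have the form $v_0=\sum_{i\ge1}c_iv_i$, with the $v_i$ ($i\ge1$) independent and all $c_i\ne0$. Then $\sum_{i,j}c_ic_j\,v_i\otimes v_j=\sum_ic_i\,v_i\otimes v_i$, which forces a single term with coefficient $1$, that is, $v_0=v_1$. Therefore $A=I_L$, where $L\ge H$ is the stabilizer of $v$.

\emph{Step 4.} Let $L'$ be a finitely generated free factor of $L$ containing $H$. Step 1 gives $I_{L'}\subseteq B'\subseteq I_L$ with $B'$ generated by $s$ elements. Since $I_{L'}$ is a direct summand of $I_L$, it is a quotient of $B'$. So $\rk L'\le s\le k$. As $H$ is strictly compressed, $L'=H$ and $s=k$. The subgroups $L'$ exhaust $L$, so $L=H$ and $A=I_H$.

Now let $J=CJ'$. The $k$ rows of $J'$ span a $\D$-space which contains the $k$-dimensional space $\D I_H$. Hence they lie in $A=I_H$, and $J'=C'J$ for a matrix $C'$ over $R$. The rows of $J$ are independent, so $CC'=1$.
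\end{proof}

\subsection{The spectral gap}

We now turn this algebraic statement into an analytic one. Let $\mathcal H$ be a Hilbert space ultrapower of $\ell^2(\F)$, along a non-principal ultrafilter on the integers. The following lemma is a linear version of the fact that a finite forest has no more edges than vertices. Its proof is a variant of the trace argument on the Cayley tree used in \cite{Lin93}.

\begin{lem}\label{lem:forest}
Let $V\subset\mathcal H$ be a finite-dimensional subspace, and put $V_i=V\cap x_i^{-1}V$. Then $\sum_i\dim V_i\le\dim V$.
\end{lem}

\begin{proof}
Let $P_i^\pm$ be the orthogonal projection of $\ell^2(\F)$ onto the functions supported on reduced words beginning with $x_i^{\pm1}$. Then
\[
\sum_i(P_i^++P_i^-)\le1\qquad\text{and}\qquad x_i^{-1}P_i^+x_i+P_i^-=1,
\]
and these relations pass to $\mathcal H$. For a finite-dimensional subspace $W$, let $t(P,W)$ be the trace of the compression of $P$ to $W$. For $P\ge0$ this increases with $W$. So
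\[
\dim V_i=t(P_i^+,x_iV_i)+t(P_i^-,V_i)\le t(P_i^+,V)+t(P_i^-,V).
\]
Now sum over $i$.
\end{proof}

\begin{prop}\label{prop:below}
Let $B$ be an $a\times k$ matrix over $R$. Suppose that in every factorization $B=B'C$ over $R$ with $C$ of size $k\times k$, the matrix $C$ has a left inverse. Then $B\colon\ell^2(\F)^k\to\ell^2(\F)^a$ is bounded below.
\end{prop}

\begin{proof}
Otherwise there is a non-zero $\eta=(\eta_1,\dots,\eta_k)\in\mathcal H^k$ with $B\eta=0$. Let $\ell$ bound the length of the words occurring in $B$, and let $V$ be the span of the vectors $g\eta_j$ with $|g|\le\ell$. Let $E$ be the quotient of the free module $R\otimes_\C V$ by the relations
\[
x_i\otimes y=1\otimes x_iy\qquad(1\le i\le r,\ y\in V_i).
\]
By Lemma \ref{lem:forest}, $E$ has a presentation with $n=\dim V$ generators and at most $n$ relations. The map $b\otimes y\mapsto by$ from $E$ to $\mathcal H$ shows that $E\ne0$.

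By induction on $|g|$, we have $g\otimes\eta_j=1\otimes g\eta_j$ in $E$ whenever $|g|\le\ell$. So the $k$ elements $1\otimes\eta_j$ generate $E$ and satisfy the relations given by the rows of $B$. That is, $E\cong R^k/M$, where $M\ne R^k$ contains the rows of $B$. Also $E\cong R^n/M'$, where $M'$ is free of rank at most $n$. Schanuel's lemma gives $M\oplus R^n\cong M'\oplus R^k$, so $M$ is free of rank at most $k$.

Let $C$ be a $k\times k$ matrix whose rows generate $M$. Then $B=B'C$ for some $B'$, so $C$ has a left inverse. This means $M=R^k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Taking adjoints in Proposition \ref{prop:prime} shows that $B=J^*$ satisfies the hypothesis of Proposition \ref{prop:below}. So $J^*$ is bounded below, and $JJ^*$ is invertible.
\end{proof}

\section{Smoothness of the density}\label{sec:reg}

In this section $H$ is strictly compressed and is not a free factor. In particular $r\ge2$.

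\begin{prop}\label{prop:reg}
There is $c'>0$ with the following property. For every integer $p\ge1$ there are smooth functions $f\ge0$ on $G^k$, one for each large $N$, such that $f\cdot m\le\mu$ and
\begin{enumerate}
\item $\|\mu-f\cdot m\|_{\TV}=O(e^{-c'N})$,
\item $\|\Delta^pf\|_1=O(N^p)$,
\item $m\big(f\log^p(1+f)\big)=O(1)$.
\end{enumerate}
\end{prop}

By \eqref{eq:casimir}, the second bound is the one satisfied by a polynomial of bounded degree and norm.

\subsection{Lifting vector fields}

We identify the tangent spaces of $G^r$ and $G^k$ with $\g^r$ and $\g^k$ by right translation. The basis $\B$ then gives orthonormal frames of divergence-free vector fields. The fields of the frame on $G^k$ are denoted by $\partial_{j,Z}$, for $1\le j\le k$ and $Z\in\B$, so that $\Delta=\sum\partial_{j,Z}^2$.

A point $\bU\in G^r$ defines a $*$-representation $\Ad=\Ad_\bU$ of $\R[\F]$ on $\g$. The derivative of a word $u$ in the direction $(Y_1,\dots,Y_r)$ is
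\begin{equation}\label{eq:fox}
\Big(\sum_i\Ad(\partial_iu)Y_i\Big)\cdot u .
\end{equation}
In particular, the differential of $\h$ is $\Ad(J)$.

Put $K=JJ^*$. Choose $\Lambda$ so that $0\le K\le\Lambda$ in every unitary representation. By Theorem \ref{thm:gap}, choose $c>0$ so that $K\ge4c$ in the regular representation. Let
\[
\Omega=\{\bU\in G^r\mid\Ad_\bU(K)>3c\}.
\]

\begin{lem}\label{lem:good}
There is $c'>0$ such that $m(G^r\setminus\Omega)=O(e^{-c'N})$.
\end{lem}

\begin{proof}
The theorem of Bordenave and Collins \cite{BC24}, in the case of the adjoint representation, states that for every fixed matrix $Q$ over $\C[\F]$, the norm of $\Ad_\bU(Q)$ converges almost surely to the norm of $Q$ in the regular representation. Taking $Q=\Lambda-K$, we see that the least eigenvalue of $\Ad_\bU(K)$ is at least $4c-o(1)$ with probability tending to one. This eigenvalue is a Lipschitz function of $\bU$, with a constant independent of $N$. The lemma follows by concentration of measure.
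\end{proof}

For $\ba=(a_1,\dots,a_r)\in\R[\F]^r$ and $Z\in\g$, let $X_{\ba,Z}$ be the vector field on $G^r$ with components $\Ad(a_i)Z$. Put $D_{\ba,Z}\phi=\dv(\phi X_{\ba,Z})$.

Choose $\theta\in C^\infty[0,\Lambda]$ with $\theta(x)=1/x$ for $x\ge c$. Expand it as $\theta=\sum_{n\ge0}\theta_nt_n$, where $t_n$ is the $n$-th Chebyshev polynomial of the interval $[0,\Lambda]$. Then $|t_n|\le1$ on this interval, and $\theta_n$ decays faster than any power of $n$. Let $\ba(j,n)$ be the $j$-th column of $J^*t_n(K)$, and define
\[
X_{j,Z}=\sum_n\theta_nX_{\ba(j,n),Z},\qquad D_{j,Z}\phi=\dv(\phi X_{j,Z}).
\]
Wherever $\Ad(K)\ge c$, the differential of $\h$ maps $X_{j,Z}$ to $\partial_{j,Z}$.

We need crude bounds on derivatives. Let $\phi$ be a polynomial of degree at most $L$ on $G^r$. Along an orbit of a field of the frame, $\phi$ is a bounded exponential sum with frequencies in $[-L,L]$. By Bernstein's inequality its derivative, which is again a polynomial of degree at most $L$, is bounded by $L\sup|\phi|$. The coefficients of $X_{\ba(j,n),Z}$ in the frame are polynomials of degree $O(n+1)$, bounded by $\sqrt\Lambda$. So for $Z\in\B$,
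\begin{equation}\label{eq:crude}
\text{their derivatives of any fixed order $q$ along the frame are }O\big((n+1)^q\big),
\end{equation}
uniformly in $N$. In particular the series defining $X_{j,Z}$ converges in $C^\infty$.

Finally, let $\psi=\beta\big(\Tr\gamma(\Ad K)\big)$. Here $\beta,\gamma\colon\R\to[0,1]$ are smooth, $\gamma=1$ on $(-\infty,2c]$, $\gamma=0$ on $[3c,\infty)$, $\beta(0)=1$ and $\beta=0$ on $[\frac12,\infty)$. Then $\psi=1$ on $\Omega$, and $\psi$ is supported where $\Ad(K)\ge2c$. Expanding $\gamma$ in Chebyshev polynomials shows, as above, that the derivatives of $\psi$ of any fixed order are bounded by a power of $N$.

\subsection{Divergences}

\begin{lem}\label{lem:algebra}
Let $\ba,\ba'\in\R[\F]^r$ be supported on words of length at most $L$, and let $\Phi\in\T$ have size $(L,d)$. Then
\[
\frac1N\sum_{Z\in\B}D_{\ba',Z}D_{\ba,Z}\Phi\qquad\text{and}\qquad\frac1N\sum_{Z\in\B}(\dv X_{\ba,Z})^2
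\]
are given, for all $N$, by elements of $\T$ of size $(O(L),d+2)$. The implied constant is absolute.
\end{lem}

\begin{proof}
By linearity we may compute with a vector $\ba$ whose only non-zero entry is a group element $a$, in position $i$. By \eqref{eq:fox}, $X_{\ba,Z}\Tr(u)$ is a linear combination of terms $\Tr(Z\,b^{-1}ub)$ with $b\in\F$.

Next put $Z'=aZa^{-1}$ and write $\partial_ia=\sum_b\epsilon_b\,b$. The derivative of $Z'$ in the direction $Y$ in the $i$-th coordinate is $\sum_b\epsilon_b[bYb^{-1},Z']$. Using \eqref{eq:complete},
\[
\dv X_{\ba,Z}=-\sum_b\epsilon_b\sum_{Y\in\B}\Tr\big([bYb^{-1},Z']\,Y\big)
=\sum_b\epsilon_b\Big(\Tr(b)\Tr(b^{-1}Z')-\Tr(b^{-1})\Tr(bZ')\Big).
\]
The term with $b=1$, the only one which could carry a factor $N$, vanishes. Therefore $D_{\ba,Z}\Phi$ is a sum of terms $\Phi'\cdot\Tr(Zv)$ with $\Phi'\in\T$ and $v\ne1$, where $\Phi'$ and $v$ do not depend on $Z$.

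Apply $D_{\ba',Z}$ to such a term and sum over $Z$. We obtain elements of $\T$ multiplied by expressions of the two forms
\begin{align*}
\sum_Z\Tr(Zv')\Tr(Zv)&=-\Tr(vv')+N^{-1}\Tr(v)\Tr(v'),\\
\sum_Z\Tr(ZbZb^{-1}v)&=-\Tr(b)\Tr(b^{-1}v)+N^{-1}\Tr(v),
\end{align*}
with $v,v'\ne1$. At most one of $b$ and $b^{-1}v$ is trivial, so both expressions lie in $N\cdot\T$. The first form also accounts for $\sum_Z(\dv X_{\ba,Z})^2$. The bound on the size is clear from the formulas.
\end{proof}

Put $\mathcal L=\sum_{j,Z}D_{j,Z}^2$, and let $\sigma$ be the vector with coordinates $\dv X_{j,Z}$.

\begin{lem}\label{lem:moments}
For every $p\ge1$ we have $\|\mathcal L^p1\|_2=O(N^p)$ and $\E|\sigma|^{2p}=O(N^p)$.
\end{lem}

\begin{proof}
Expand all the vector fields in their Chebyshev series:
\[
N^{-p}\mathcal L^p1=\sum_{n_1,\dots,n_{2p}}\theta_{n_1}\cdots\theta_{n_{2p}}\,\Phi_{n_1,\dots,n_{2p}} .
\]
Let $\Phi$ be one of the real-valued functions on the right, and let $n=1+\max n_i$. In this proof $C$ denotes constants depending only on $H$ and $p$. By Lemma \ref{lem:algebra}, $\Phi^2$ is given by an element of $\T$ of size $(Cn,C)$. By \eqref{eq:crude}, $\Phi^2\le C(nN)^C$ for all $N$. Apply Lemma \ref{lem:markov} with $e=0$. It gives $\E\Phi^2\le Cn^C$ for $N\ge4D^4$, where $D\le Cn^2$. For smaller $N$ the pointwise bound gives the same conclusion. The coefficients $\theta_n$ decay faster than any power, so the first assertion follows from the triangle inequality.

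Similarly, $\sigma=\sum_n\theta_n\sigma_n$, where $(|\sigma_n|^2/N)^p$ lies in $\T$, has size $(C(n+1),C)$, and is bounded by $C((n+1)N)^C$. The same argument gives $\E|\sigma_n|^{2p}\le C(n+1)^CN^p$, and we sum in $L^{2p}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reg}}

Let $\Psi$ be a smooth function supported in the support of $\psi$. There $\h$ is a submersion, so the image of $\Psi\cdot m$ under $\h$ has a smooth density $\h_*\Psi$. Clearly $\|\h_*\Psi\|_1\le\|\Psi\|_1$. On this support, $X_{j,Z}(\phi\circ\h)=(\partial_{j,Z}\phi)\circ\h$ for every smooth $\phi$. Integration by parts therefore gives
\begin{equation}\label{eq:ibp}
\partial_{j,Z}\,\h_*\Psi=\h_*(D_{j,Z}\Psi).
\end{equation}

Take $\Psi=\psi^{2p}$ and $f=\h_*\Psi$. Then $f\cdot m\le\mu$, and the first assertion is Lemma \ref{lem:good}. By \eqref{eq:ibp}, $\|\Delta^pf\|_1\le\|\mathcal L^p\Psi\|_1$. On the open set $\Omega$ we have $\mathcal L^p\Psi=\mathcal L^p1$. On its complement, which has exponentially small measure, $\mathcal L^p\Psi$ is bounded by a power of $N$. So the second assertion follows from Lemma \ref{lem:moments}.

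For the third, let $X\psi$ be the vector with coordinates $X_{j,Z}\psi$. It vanishes on $\Omega$ and is bounded by a power of $N$. By \eqref{eq:ibp}, $\nabla f/f$ is the conditional expectation of $\sigma+2p\,X\psi/\psi$ given $\h$, with respect to the measure $\Psi\cdot m$. By Jensen's inequality and Lemma \ref{lem:moments},
\[
\int_{f>0}f\,|\nabla f/f|^{2p}\,dm\le\E\,|\psi\sigma+2p\,X\psi|^{2p}=O(N^p).
\]
Since $\nabla f=0$ where $f=0$, the same bound holds with $f_1=1+f$ in place of $f$. Put
\[
\ell=1+\log f_1,\qquad u=f_1\ell^{p-1},\qquad M=m(f_1\ell^p).
\]
Then $\log u\ge\ell-1$ and $|\nabla\log u|\le p\,|\nabla f_1/f_1|$. Also $1\le m(u)\le M$, and $m(u)\le2M^{1-1/p}$ by H\"older's inequality. So \eqref{eq:LSI} and H\"older's inequality give
\[
M\le m(u)+m(u)\log m(u)+\frac{p^2}N\,M^{1-1/p}\,m\big(f_1|\nabla f_1/f_1|^{2p}\big)^{1/p}
\le M^{1-1/p}\big(2\log M+O(1)\big).
\]
Hence $M=O(1)$, which is the third assertion.\qed

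\section{Fourier components of small degree}\label{sec:fourier}

\subsection{The leading term}

The following argument extends that of Brodsky \cite{Bro22} for $k=1$. It is a counterpart of the M\"obius inversion in \cite{PP15}.

\begin{prop}\label{prop:kappa}
For every $H$ we have $\kappa(H)\ge\pi(H)-k$.
\end{prop}

\begin{proof}
Let $T=\Tr(u_1)\cdots\Tr(u_\ell)$ with $1\ne u_i\in H$. For a pair $(\Sigma,f)$ as in Theorem \ref{thm:MP}, let $L(f)$ be the subgroup generated by $H$ and the image of $f$. We claim that
\begin{equation}\label{eq:rank}
\rk L(f)\le k-\chi(\Sigma).
\end{equation}
Add the components of $\Sigma$ one at a time, and let $L_0\ge H$ be the subgroup generated so far. Suppose the next component has genus $g$ and boundary words $u_1,\dots,u_b$. It adds $2g+b-1$ generators: the images $a_i,a_i'$ of the handles, and the images $s_1,\dots,s_{b-1}$ of arcs joining the marked points. These satisfy
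\[
\prod_{i\le g}[a_i,a_i']\cdot\prod_{j<b}s_ju_js_j^{-1}\cdot u_b=1 .
\]
The left side is a non-trivial element of the free group $L_0*\F_{2g+b-1}$. By the Hopf property, the rank increases by at most $2g+b-2$. This proves \eqref{eq:rank}.

Fix $\chi_0>k-\pi(H)$. Let $c(L)$ be the sum of $\chi^{(2)}(\MCG(f))$ over the pairs with $\chi(\Sigma)=\chi_0$ and $L(f)=L$. It is non-zero for only finitely many $L$. For finitely generated $L\ge H$, let $\E_LT$ be the expectation obtained by substituting independent Haar matrices for a basis of $L$. Applying Theorem \ref{thm:MP} to the free group $L$ shows that the coefficient of $N^{\chi_0}$ in $\E_LT$ is $\sum_{H\le L'\le L}c(L')$.

Suppose that $c(L)\ne0$ for some $L\ne H$, and take a minimal such $L$. By \eqref{eq:rank}, $\rk L<\pi(H)$, so $H$ is a free factor of $L$ and $\E_LT=\E_HT$. Comparing coefficients gives $c(H)+c(L)=c(H)$, a contradiction. Hence $\mu(T)=\E_\F T$ and $m(T)=\E_HT$ have the same coefficient of $N^{\chi_0}$.
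\end{proof}

\subsection{Decay with the degree}

The next proposition extends to subgroups an estimate of Magee and de la Salle for a single word \cite[Theorem 3.1]{MdlS26}. We use their idea that traceless tensors exclude certain matchings.

\begin{prop}\label{prop:linear}
Let $H$ be strictly compressed, let $\mathsf V$ be the vertex set of $\Gamma_H$, and put $\delta=1/(6|\mathsf V|^2)$. For every fixed irreducible representation $\rho$ of $G^k$,
\[
\|\mu^\rho\|_2=O\big(N^{-\delta|\rho|}\big).
\]
\end{prop}

\begin{proof}
The measure $\mu$ is invariant under simultaneous conjugation, and hence so is $\mu^\rho$. It is therefore enough to bound $\mu(\phi)$, uniformly over the conjugation-invariant unit vectors $\phi$ in a fixed isotypic component of degree $l=|\rho|$.

\emph{Step 1: passing to the core graph.} Let $\mathsf E$ be the edge set of $\Gamma_H$. Holonomy along the basis loops is a map $G^{\mathsf E}\to G^k$ which preserves Haar measure. The pullback of $\phi$ is a unit vector in $L^2(G^{\mathsf E})$, invariant under the gauge action of $G^{\mathsf V}$. We recover $\mu(\phi)$ by placing on every edge the Haar matrix given by its label, and taking the expectation.

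Decompose the pullback into isotypic components $(\sigma_e)_{e\in\mathsf E}$. Each $\sigma_e$ has degree at most $2l$, so there are boundedly many components. The edges outside the spanning tree carry representations of total degree $l$, so $n=\sum_e|\sigma_e|\ge l$. It suffices to treat one gauge-invariant component of norm one. By Schur orthogonality it has the form
\[
\prod_e(\dim\sigma_e)^{1/2}\cdot\Big\langle\bigotimes_e\sigma_e(g_e),\ \Xi\Big\rangle
\]
for a unit tensor $\Xi$. The product in front is at most $N^{n/2}$.

Realize $\sigma_e$ in the traceless tensors of type $(a_e,b_e)$, with $a_e+b_e=|\sigma_e|$. Draw $a_e$ \emph{strands} along $e$ directed forwards, and $b_e$ directed backwards. Then $\Xi$ has one index for each of the $2n$ ends of the $n$ strands. It is killed by every contraction of two indices on the same half-edge.

\emph{Step 2: expanding the tensor.} By gauge invariance and the first fundamental theorem of invariant theory, $\Xi=\sum_\omega c_\omega[\omega]$ for large $N$. Here $\omega$ runs over the matchings of the $2n$ ends in which every pair consists of an incoming and an outgoing end at the same vertex. The unit tensor $[\omega]$ is $N^{-n/2}$ times the corresponding product of Kronecker symbols. We have $\langle[\omega],[\omega']\rangle=N^{-d(\omega,\omega')}$, where $d$ is the number of transpositions needed to pass from one matching to the other. In particular $c_\omega=O(1)$.

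Call a pair a \emph{backtrack} if its two ends are on the same half-edge, and let $b(\omega)$ be the number of backtracks. We claim that
\begin{equation}\label{eq:back}
c_\omega=O\big(N^{-b(\omega)/4}\big).
\end{equation}
If $b(\omega)>0$, then $\Xi$ is orthogonal to $[\omega]$, so $c_\omega=-\sum_{\omega'\ne\omega}c_{\omega'}N^{-d(\omega,\omega')}$. Since $b(\omega)-b(\omega')\le2d(\omega,\omega')$, this gives
\[
|c_\omega|N^{b(\omega)/4}\le O(N^{-1/2})\max_{\omega'}|c_{\omega'}|N^{b(\omega')/4}.
\]
For large $N$ the maximum is thus attained at a matching without backtracks, which proves \eqref{eq:back}.

\emph{Step 3: integrating.} The Weingarten formula \cite{CS06} writes the expectation as a sum over two matchings $\alpha,\beta$ of the strands. Each of them pairs forward strands with backward strands of the same label. The matching $\alpha$ contracts the indices at the initial vertices of the edges, and $\beta$ those at the terminal vertices. The weight is $O(N^{-n/2-d})$, where $d=d(\alpha,\beta)$.

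A term vanishes on $\Xi$ if $\alpha$ or $\beta$ pairs two strands of the same edge. We discard these terms, and then substitute the expansion of Step 2. The contribution of $(\omega,\alpha,\beta)$ is
\[
O\big(N^{n/2}\cdot N^{-n/2-d}\cdot N^{-b(\omega)/4}\cdot N^{-n/2+z}\big),
\]
where $z$ is the number of cycles formed on the $2n$ ends by $\omega$ together with $\alpha$ and $\beta$.

No cycle contains just one pair of $\omega$. Indeed, its two ends would lie at one vertex, on the same side of edges with the same label. As $\Gamma_H$ is folded, they would lie on the same edge, and we have discarded this case. Call a cycle \emph{long} if it contains at least three pairs of $\omega$, and let $p$ be the number of pairs of $\omega$ in long cycles. Then $z\le(n-p)/2+p/3$. So the contribution is
\begin{equation}\label{eq:contribution}
O\big(N^{-d-b(\omega)/4-p/6}\big).
\end{equation}

\emph{Step 4: malnormality.} The matching $\omega$ concatenates the strands into closed paths in $\Gamma_H$. Call a strand $s$ \emph{bad} if $\alpha(s)\ne\beta(s)$, or if the pair of $\omega$ which follows $s$ is a backtrack or lies in a long cycle. There are at most $4d+b(\omega)+p$ bad strands.

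Suppose that $|\mathsf V|^2$ consecutive strands $s_1,s_2,\dots$ of one closed path are not bad; we allow the sequence to wind around the path. They spell a reduced word. Put $s_t'=\alpha(s_t)=\beta(s_t)$. The pair of $\omega$ between $s_t$ and $s_{t+1}$ lies in a cycle containing exactly two pairs of $\omega$, so $s_{t+1}'$ is followed by $s_t'$. Hence $s_1',s_2',\dots$, with their directions reversed, form a second path spelling the same word. The two paths use different edges at every step. Since $\Gamma_H$ is folded, they are at different vertices at all times. Some pair of distinct vertices must then occur twice, contradicting Lemma \ref{lem:malnormal}.

So at least $n/|\mathsf V|^2$ strands are bad, and
\[
d+\frac{b(\omega)}4+\frac p6\ \ge\ \frac{4d+b(\omega)+p}6\ \ge\ \delta n\ \ge\ \delta l .
\]
There are boundedly many triples $(\omega,\alpha,\beta)$, so \eqref{eq:contribution} completes the proof.
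\end{proof}

\begin{cor}\label{cor:uniform}
Let $H$ be strictly compressed. For all large $N$ and all $1\le l\le2N^{\delta/64}$,
\[
\|\mu_l\|_2\le N^{-\delta l/2}.
\]
\end{cor}

\begin{proof}
Let $\rho=\rho_1\otimes\dots\otimes\rho_k$ have degree $l$, and let $h_j'$ be a copy of $h_j$ in $r$ new letters. Then
\[
\|\mu^\rho\|_2^2=\dim\rho\cdot\E\Phi,\qquad\text{where}\quad\Phi=\prod_j\chi_{\rho_j}\big(h_jh_j'^{-1}\big).
\]
The function $\Phi$ is given by an element of the algebra $\T$ for $\F_{2r}$, of size $(Cl,l)$, where $C$ denotes constants depending only on $H$. We have $|\Phi|\le\dim\rho\le N^l$. By Proposition \ref{prop:linear}, $\E\Phi=O(N^{-l-2\delta l})$ for fixed $\rho$. Apply Lemma \ref{lem:markov} with $M=1$, $d=l$ and $e=l+2\delta l$. Here $D\le Cl^2$, so $N\ge4D^4$ in the stated range, and
\[
\|\mu^\rho\|_2^2\le3(4D^4)^{(2+2\delta)l}N^{-2\delta l}\le\big(Cl^{32}N^{-2\delta}\big)^l .
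\]
There are at most $C^l$ representations of degree $l$, and $l^{32}\le CN^{\delta/2}$. The result follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Total variation}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
We may assume that $H$ is not a free factor. Put $n=\lfloor N^{\delta/64}\rfloor$. We first show that for every $p\ge1$,
\begin{equation}\label{eq:truncate}
\|\mu-\mu_{\le n}\cdot m\|_{\TV}=O\big(n^{-p/4}\big).
\end{equation}
Let $f$ be given by Proposition \ref{prop:reg}, and put $\nu=f\cdot m$. Let $\phi$ be a real function with $|\phi|\le1$. All estimates below are uniform in $\phi$. Define
\[
t=\frac1{N\sqrt n},\qquad S=1-(1-P_t)^p .
\]
The operator $S$ is self-adjoint with spectrum in $[0,1]$, and $|S\phi|\le2^p$. Since $\|(1-P_t)^pf\|_1\le t^p\|\Delta^pf\|_1$, Proposition \ref{prop:reg} gives
\begin{equation}\label{eq:s1}
\mu(\phi)=\nu(S\phi)+O\big(n^{-p/2}\big).
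\end{equation}

Write $S\phi=\phi_0+\phi_1$, where $\phi_0$ is the projection onto the polynomials of degree at most $n$. Then $\|\phi_0\|_2\le1$. By \eqref{eq:casimir}, $\|\phi_1\|_2\le p\,e^{-\sqrt n/2}$. By \eqref{eq:hyper} and Corollary \ref{cor:uniform}, for large $N$,
\[
\|\mu_{\le2n}\|_{n+1}\le\sum_{l\le2n}n^{2l}N^{-\delta l/2}\le2 .
\]
Hence, by H\"older's inequality and \eqref{eq:hyper} again,
\begin{equation}\label{eq:square}
\mu(\phi_0^2)=m(\phi_0^2\,\mu_{\le2n})\le2\,\|\phi_0\|_{2+2/n}^2\le2(1+2/n)^{4n}=O(1).
\end{equation}

Let $W=\{|\phi_1|>e^{-\sqrt n/4}\}$, so that $m(W)\le p^2e^{-\sqrt n/2}$. The third part of Proposition \ref{prop:reg} gives
\[
\nu(W)\le e^{\sqrt n/4}m(W)+\nu\big(f>e^{\sqrt n/4}\big)=O\big(n^{-p/2}\big).
\]
On $W$ we use $|\phi_1|\le2^p+|\phi_0|$. By \eqref{eq:square} and the Cauchy--Schwarz inequality, we get $\nu(|\phi_1|)=O(n^{-p/4})$. For the same reason, $(\mu-\nu)(|\phi_0|)$ is exponentially small in $N$. Therefore
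\begin{equation}\label{eq:s2}
\nu(S\phi)=\mu(\phi_0)+O\big(n^{-p/4}\big)=m(\phi\cdot S\mu_{\le n})+O\big(n^{-p/4}\big).
\end{equation}
Finally, by \eqref{eq:casimir} and Corollary \ref{cor:uniform},
\[
\|(1-S)\mu_{\le n}\|_2\le\sum_{1\le l\le n}(2l/\sqrt n)^pN^{-\delta l/2}=O\big(n^{-p/2}\big).
\]
Together with \eqref{eq:s1} and \eqref{eq:s2}, this proves \eqref{eq:truncate}.

Now let $A>0$. Take $p$ large in \eqref{eq:truncate}, and fix any $l\ge2A/\delta$. By Corollary \ref{cor:uniform}, $\|\mu_{\le n}-\mu_{\le l}\|_2=O(N^{-A})$. So
\begin{equation}\label{eq:final}
\|\mu-\mu_{\le l}\cdot m\|_{\TV}=O(N^{-A}),
\end{equation}
which is the first assertion. The inequality $\kappa(H)\ge\pi(H)-k$ is Proposition \ref{prop:kappa}.

It remains to estimate $\|\mu_{\le l}-1\|_1$ for fixed $l$. By \eqref{eq:hyper} with $q=4$ and H\"older's inequality, this is comparable to $\|\mu_{\le l}-1\|_2$. The latter is the norm of the functional $\mu-m$ on the space of conjugation-invariant polynomials of degree at most $l$. This space is spanned by the trace monomials of total length at most $l$, where words are taken up to conjugacy in $H$. By Fact \ref{fact:gauss} for the free group $H$, their Gram matrix converges to an invertible matrix. Hence
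\[
\|\mu_{\le l}-1\|_1=\Theta\Big(\max_T|\mu(T)-m(T)|\Big),
\]
with $T$ running over this finite set. If $\kappa(H)<\infty$, the right side is $\Theta(N^{-\kappa(H)})$ once $l$ is large enough, and we take $A>\kappa(H)$ in \eqref{eq:final}. If $\kappa(H)=\infty$, the right side is zero for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first part follows from Theorem \ref{thm:expansion}. For the second, let $H\le L$ with $\rk L<k$. Then $\h$ factors through a smooth map $G^{\rk L}\to G^k$, so its image has Haar measure zero.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary \ref{cor:closure}]
The subgroup $\overline H$ is strictly compressed. The two laws are the images of $\mu_{\overline H}$ and of $m$ under the same map, and this does not increase total variation distance. Apply Theorem \ref{thm:main}. If $\overline H$ is a free factor, the two laws are equal.
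\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spectra}]
We may assume that the $w_j$ are cyclically reduced. Take new letters $y_1,\dots,y_k$, and let $H$ be generated by the words $y_jw_jy_j^{-1}$. These have the same spectra as the $w_j$, so it suffices to show that $H$ is strictly compressed. By Section \ref{sec:prelim}, we need only check that every proper folded quotient of $\Gamma_H$ has rank greater than $k$.

The graph $\Gamma_H$ consists of $k$ circles, each joined to the root by an edge labeled $y_j$. In a quotient, let $\Gamma_0$ be the image of the circles. It has no leaves, so each of its components has Euler characteristic at most zero. If $\Gamma_0$ contains the root, the rank is $k+1-\chi(\Gamma_0)>k$. Otherwise the rank is $k-\chi(\Gamma_0)$, and this equals $k$ only if $\Gamma_0$ is a disjoint union of circles. The hypotheses on the $w_j$ then force the $k$ circles to map isomorphically onto distinct components. So the quotient is $\Gamma_H$ itself.
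\end{proof}

Finally, we justify Remark \ref{rem:boundary}. Suppose that $u\ne1$ and $u'=gug^{-1}$ both lie in $H$, with $g\notin H$. If $u$ and $u'$ are not conjugate in $H$, then $\Tr(u)-\Tr(u')$ vanishes $\mu$-almost surely, while under $m$ it has a non-degenerate Gaussian limit by Fact \ref{fact:gauss}. If they are conjugate in $H$, some element outside $H$ commutes with $u$. Then $u$ is a higher power in $\F$ than in $H$, so $\Tr(u)$ has different limit laws under $\mu$ and $m$. In both cases $\|\mu-m\|_{\TV}$ stays bounded away from zero.

\section{Open Questions}\label{sec:open}

\begin{enumerate}
\item Let $H$ be malnormal with $\pi(H)=\rk H$. Does $\|\mu_H-m\|_{\TV}$ tend to zero? Section \ref{sec:fourier} uses only malnormality, so the components of small degree are no obstruction. But $\h$ then factors through a map between manifolds of the same dimension, and Proposition \ref{prop:prime} fails.

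\item Is $\kappa(H)$ finite whenever $H$ is not a free factor? For strictly compressed $H$, Theorem \ref{thm:expansion} shows that this is equivalent to a polynomial lower bound on $\|\mu_H-m\|_{\TV}$. A positive answer would mean that unitary groups, like symmetric groups, detect free factors. We do not prove this here.

\item Does Theorem \ref{thm:main} hold, with the same exponent, for orthogonal and symplectic groups? Theorem \ref{thm:gap} does not involve the compact group, so it is available for these families too.
\end{enumerate}

\begin{thebibliography}{CGTV24}

\bibitem[AF25]{AF25} D. Ascari and J. Fruchter. Virtual homological torsion in graphs of free groups with cyclic edge groups. arXiv:2505.20960, 2025.

\bibitem[AGL24]{AGL24} N. Avni, I. Glazer and M. Larsen. Fourier and small ball estimates for word maps on unitary groups. arXiv:2402.11108, 2024.

\bibitem[BC24]{BC24} C. Bordenave and B. Collins. Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations. \emph{Invent. Math.} 237, 2024.

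\bibitem[BGL14]{BGL14} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[Bro22]{Bro22} Y. Brodsky. Word measures on unitary groups: improved bounds for small representations. arXiv:2208.11957, 2022.

\bibitem[CGTV24]{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel. A new approach to strong convergence. arXiv:2405.16026, 2024.

\bibitem[CN26]{CN26} B. Collins and M. Nagatsu. Smooth multi-trace statistics of classical ensembles: large $N$ expansions, cumulants, and matrix integrals. arXiv:2602.04614, 2026.

\bibitem[Coh06]{Coh06} P. M. Cohn. \emph{Free Ideal Rings and Localization in General Rings}. Cambridge University Press, 2006.

\bibitem[C\'S06]{CS06} B. Collins and P. \'Sniady. Integration with respect to the Haar measure on unitary, orthogonal and symplectic group. \emph{Comm. Math. Phys.} 264:773--795, 2006.

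\bibitem[DV96]{DV96} W. Dicks and E. Ventura. \emph{The Group Fixed by a Family of Injective Endomorphisms of a Free Group}. Contemp. Math. 195, Amer. Math. Soc., 1996.

\bibitem[FG16]{FG16} A. Figalli and A. Guionnet. Universality in several-matrix models via approximate transport maps. \emph{Acta Math.} 217:81--176, 2016.

\bibitem[GHW26]{GHW26} A. Guionnet, J. Huang and X. Wang. Bulk universality for polynomials of Wigner matrices. arXiv:2612.10014, 2026.

\bibitem[Jai24]{Jai24} A. Jaikin-Zapirain. Free groups are $L^2$-subgroup rigid. arXiv:2403.09515, 2024.

\bibitem[Koi89]{Koi89} K. Koike. On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters. \emph{Adv. Math.} 74:57--86, 1989.

\bibitem[Lew74]{Lew74} J. Lewin. Fields of fractions for group algebras of free groups. \emph{Trans. Amer. Math. Soc.} 192:339--346, 1974.

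\bibitem[Lin93]{Lin93} P. A. Linnell. Division rings and group von Neumann algebras. \emph{Forum Math.} 5:561--576, 1993.

\bibitem[LST19]{LST19} M. Larsen, A. Shalev and P. H. Tiep. The probabilistic Waring problem for finite simple groups. \emph{Ann. of Math.} 190:561--608, 2019.

\bibitem[MdlS26]{MdlS26} M. Magee and M. de la Salle. Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations. \emph{Geom. Funct. Anal.} 36:152--200, 2026. Numbering as in arXiv:2409.03626.

\bibitem[Mix26]{Mix26} Character estimates in compact Lie groups and $L^q$-mixing of word measures. arXiv:2612.09211, 2026.

\bibitem[MP19]{MP19} M. Magee and D. Puder. Matrix group integrals, surfaces, and mapping class groups I: $\mathrm U(n)$. \emph{Invent. Math.} 218:341--411, 2019.

\bibitem[MP21]{MP21} M. Magee and D. Puder. Surface words are determined by word measures on groups. \emph{Israel J. Math.} 241:749--774, 2021.

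\bibitem[M\'SS07]{MSS07} J. A. Mingo, P. \'Sniady and R. Speicher. Second order freeness and fluctuations of random matrices II. Unitary random matrices. \emph{Adv. Math.} 209:212--240, 2007.

\bibitem[PP15]{PP15} D. Puder and O. Parzanchevski. Measure preserving words are primitive. \emph{J. Amer. Math. Soc.} 28:63--97, 2015.

\bibitem[R\u{a}d06]{Rad06} F. R\u{a}dulescu. Combinatorial aspects of Connes's embedding conjecture and asymptotic distribution of traces of products of unitaries. In \emph{Proceedings of the Operator Algebra Conference, Bucharest}. Theta Foundation, 2006.

\bibitem[Wil21]{Wil21} H. Wilton. On the profinite rigidity of surface groups and surface words. \emph{C. R. Math.} 359:119--122, 2021.

\end{thebibliography}

\end{document}
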